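# The Correlation Length of the Random-field XY Model at Zero Temperature in Three and Four Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the XY model in an isotropic Gaussian random field of strength $\varepsilon$. In dimension $d\le4$, every such field destroys long-range order. The Imry–Ma argument predicts that order nevertheless survives up to the length $\varepsilon^{-2}$ when $d=3$, and up to an exponentially large length when $d=4$. We prove that in three dimensions the correlation length is $\varepsilon^{-2}$ up to logarithmic factors. In the critical dimension four, we prove that it lies between $\exp(c\varepsilon^{-1/40})$ and $\exp(C\varepsilon^{-2})$. The main results are the lower bounds, which hold for the cosine interaction with vortices allowed. The proof constructs, scale by scale, a closed loop of almost critical configurations, and uses this loop to calibrate the energy.

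## 1. Introduction

The random-field XY model is a basic description of a continuous order parameter coupled to frozen impurities. It is used for disordered magnets, charge density waves and pinned vortex lattices. Larkin (1970) and Imry and Ma (1975) predicted its behavior by comparing two energies. Turning the spins in a box of side $\ell$ costs elastic energy of order $\ell^{d-2}$, and can gain field energy of order $\varepsilon\ell^{d/2}$. For $d<4$ the two balance at $\ell\approx\varepsilon^{-2/(4-d)}$. For $d=4$ every scale contributes equally, and order is expected to be lost only when $\log\ell$ is of order $\varepsilon^{-2}$.

Rigorous work on this prediction has addressed the loss of order. Aizenman and Wehr (1990) proved that the magnetization vanishes for $d\le4$. Dario, Harel and Peled (2024) made this quantitative, with a power of the system size $L$ for $d\le3$ and a bound of order $(\log\log L)^{-1/2}$ for $d=4$. For Ising spins the critical dimension is two, and Ding and Wirth (2023) showed that the zero-temperature correlation length there is $\exp(\Theta(\varepsilon^{-4/3}))$.

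For XY spins, the other half of the prediction is that order persists below the Imry–Ma length. To our knowledge, this has remained open for $d=3$ and $d=4$. A direct energy comparison, recalled in Section 2, reaches only the length $\varepsilon^{-1}$.

There are three obstacles. First, the ground state is rough, and its lattice-scale energy is far larger than the cost of a macroscopic twist. Second, the cosine interaction lacks the exact invariance under tilts that is available for quadratic interactions (see Dembin, Elboim, Hadas and Peled, 2024). Third, competing configurations may contain vortices of any size.

### 1.1 Contributions of This Work

Our main result, Theorem 8, shows that the ground state on a torus of side $L$ is almost fully magnetized whenever $\varepsilon L^{(4-d)/2}$ is smaller than a fixed negative power of $\log L$. We add a short upper bound based on two classical inequalities. Table 1 lists the consequences for the correlation length $\xi(\varepsilon)$ defined in (2).

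**Table 1.** Bounds on $\xi(\varepsilon)$ as $\varepsilon\to0$.

| $d$ | Energy comparison | Lower bound proved here | Upper bound |
|---|---|---|---|
| 3 | $c\varepsilon^{-1}$ | $c\varepsilon^{-2}\log^{-80}(1/\varepsilon)$ | $C\varepsilon^{-2}$ |
| 4 | $c\varepsilon^{-1}$ | $\exp(c\varepsilon^{-1/40})$ | $\exp(C\varepsilon^{-2})$ |

Thus the exponent is determined in three dimensions. In four dimensions the growth is exponential in a power of $1/\varepsilon$, but we do not identify that power.

The first ingredient is an iteration that solves the Euler–Lagrange equation one scale at a time, uniformly over smooth complex backgrounds. Scale-by-scale treatments of random equations are familiar from Kupiainen (2016) and Duch (2021), and of random fields from Bricmont and Kupiainen (1988). Crawford (2014) used a single field-dependent change of variables for the XY model in a uniaxial field. Our iteration has finite range and keeps the global symmetries of the model exactly. The new terms at each scale can then be handled by Hoeffding's inequality and Cauchy's estimate.

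The second ingredient is a lattice version of Weierstrass's calibration by a field of extremals. See Cabré, Erneta and Felipe-Navarro (2024) for a nonlocal form of this classical method. For circle-valued spins the calibration is multivalued, and its period is a current that couples to vortices. The same iteration bounds this current, so all vortex configurations are treated by one inequality.

### 1.2 Organization and Notations

Section 2 defines the model and Section 3 introduces the norms. Sections 4 and 5 present the iteration and the calibration. Section 6 states the main result, and Section 7 applies it to the correlation length. Section 8 lists what remains open. The technical proofs are in the Appendix.

Throughout, $d\in\{3,4\}$, $s=(4-d)/2$, and $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$. Balls $B(x,R)$ refer to the sup-distance on $\mathbb T$. For functions on $\mathbb T$, put
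$$\langle f,g\rangle=\sum_xf(x)g(x),\qquad \operatorname{avg}f=L^{-d}\sum_xf(x),\qquad \nabla_\mu f(x)=f(x+e_\mu)-f(x).$$
Iterated differences are written $\nabla^\gamma$. An edge field is a family $(f_\mu)_{\mu\le d}$, with $\operatorname{div}f(x)=\sum_\mu\{f_\mu(x)-f_\mu(x-e_\mu)\}$. Pairings and norms of edge fields include the sum over $\mu$.

Let $\Delta=\operatorname{div}\nabla$. The mean-zero Green function $G$ satisfies $-\Delta(G*f)=f-\operatorname{avg}f$. The letters $c$ and $C$ denote positive absolute constants.

## 2. The Random-field XY Model

Let $h_x=(h_{1,x},h_{2,x})$, $x\in\mathbb T$, be independent standard Gaussian vectors in $\mathbb R^2\cong\mathbb C$. For $0<\varepsilon\le1$, the energy of the spins $\sigma_x=e^{i\theta_x}$ is
$$H(\theta)=\sum_{x,\mu}\{1-\cos\nabla_\mu\theta(x)\}+\sum_xU_x(\theta_x),\qquad U_x(t)=-\varepsilon(h_{1,x}\cos t+h_{2,x}\sin t).\tag{1}$$
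A ground state is a minimizer of $H$. It is almost surely unique as a spin configuration, since the minimal energy is concave in $h$ and hence differentiable almost everywhere. The magnetization of the ground state and the correlation length are
$$m_L=\operatorname{avg}\sigma,\qquad \xi(\varepsilon)=\min\{L\ge3:\ \mathbb E|m_L|\le1/2\}.\tag{2}$$

Comparing the ground state with the best constant configuration gives $\|\nabla\sigma\|_2^2\le4\varepsilon^2\sum_{i=1,2}\langle h_i,G*h_i\rangle$. The Poincaré inequality then gives $\mathbb E(1-|m_L|^2)\le C\varepsilon^2L^2$. This is the energy comparison in Table 1.

To write the Euler–Lagrange equation, define for functions $\theta$ and $u$
$$\tau(\theta)(x)=-U_x'(\theta_x),\qquad N_\mu(\theta)=\sin\nabla_\mu\theta-\nabla_\mu\theta,$$
$$M_\mu(\theta,u)(x)=\tfrac12\{u(x)+u(x+e_\mu)\}\sin\nabla_\mu\theta(x).$$
With $S=\tau+\operatorname{div}N$, the critical points of $H$ solve $-\Delta\theta=S(\theta)$. The field $M$ will measure the coupling to vortices.

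We call $\tau$, $N_\mu$ and $M_\mu$ *observables*, and denote any of them by $O(\theta,u)$. Each has a *weight* $w$, which is $2$ for $\tau$ and $1$ for $N_\mu$ and $M_\mu$. All of them are entire functions of complex $\theta$ and $u$.

## 3. Preliminaries on Multiscale Norms

Sections 3 to 6 work under the following condition, where $\Lambda_0$ is a sufficiently large absolute constant.

**Condition 1.** The integer $\Lambda$ satisfies $\Lambda\ge\max\{\Lambda_0,\log L\}$ and $\varepsilon L^s\le\Lambda^{-40}$.

Put $\ell_k=\Lambda^k$, and let $K$ be the largest integer with $\ell_K\le L$. Then $K+1\le\Lambda/2$. For $f:\mathbb T\to\mathbb C$, define
$$|f|_k=\max_{0\le|\gamma|\le4}\ell_k^{|\gamma|}\|\nabla^\gamma f\|_\infty,\qquad [f]_k=\max_{1\le|\gamma|\le4}\ell_k^{|\gamma|}\|\nabla^\gamma f\|_\infty.$$
We have $|fg|_k\le C|f|_k|g|_k$. For $j\le k$ we also have $|f|_j\le|f|_k$ and $[f]_j\le(\ell_j/\ell_k)[f]_k$.

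A *$k$-test* is a function $\zeta$ with $|\zeta|_k\le1$ that is supported in a ball of radius $\ell_k$. Observables are measured in the weak norms
$$\|f\|_{k,w}=\ell_k^{\,w-d}\sup\{|\langle\zeta,f\rangle|:\ \zeta\text{ is a }k\text{-test}\}.$$
For each $k\le K$, fix a partition of unity $(\chi_z^k)_{z\in Z_k}$. The set $Z_k\subset\mathbb T$ is $c\ell_k$-separated, $\chi^k_z$ is supported in $B(z,\ell_k)$, and $|\chi_z^k|_k\le C$.

We split $G$ according to the same scales. Fix an even smooth function $\vartheta$ that equals one on $[-\frac14,\frac14]^d$ and vanishes outside $[-\frac13,\frac13]^d$. Put $G_0=0$ and $G_{K+1}=G$. For $1\le k\le K$, put $G_k(x)=G(x)\vartheta(x/\ell_k)$, with $x$ represented in $[-L/2,L/2)^d$. The kernels $\Gamma_k=G_{k+1}-G_k$, $0\le k\le K$, are even, are supported in $B(0,\ell_{k+1})$, and sum to $G$.

**Lemma 1.** *Let $k\le K$ and $w\in\{1,2\}$.*

*(i) If $\zeta$ is supported in a ball of radius $q\ell_k$ with $q\ge1$, then $|\langle\zeta,f\rangle|\le Cq^d\ell_k^{\,d-w}|\zeta|_k\|f\|_{k,w}$.*

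*(ii) If $|\gamma|=2-w$, then $|\Gamma_k*\nabla^\gamma f|_k\le C\Lambda^4\|f\|_{k,w}$.*

## 4. The Multiscale Iteration

### 4.1 Construction and Symmetries

We define maps $\Phi_k$ that add to a background $b:\mathbb T\to\mathbb C$ the fluctuations on scales up to $\ell_k$. Let $J=\lfloor\Lambda/4\rfloor$ and $\Phi_0(b)=b$. Given $\Phi_k$ with $k\le K$, put
$$Q_k(b)=\Gamma_k*S(\Phi_k(b)),\qquad b^{(0)}=b,\qquad b^{(i+1)}=b+Q_k(b^{(i)}),$$
$$T_k(b)=b^{(J)},\qquad \Phi_{k+1}=\Phi_k\circ T_k.$$
These maps are entire in $b$ for every $h$. For an observable $O$ and a direction $v:\mathbb T\to\mathbb C$, write
$$O_k(b,v)=O\big(\Phi_k(b),D\Phi_k(b)v\big).$$
By the chain rule,
$$O_{k+1}(b,v)=O_k\big(T_k(b),DT_k(b)v\big).\tag{3}$$

**Lemma 2.** *(i) The value $O_k(b,v)(x)$ depends only on the restrictions of $b$, $v$ and $h$ to $B(x,\Lambda\ell_k)$.*

*(ii) Let $a\in\mathbb R$, and let $\iota f(y)=f(2x-y)$ be the reflection through a site $x$. Showing the dependence on $h$, we have*
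$$\Phi_k(b+a;e^{ia}h)=\Phi_k(b;h)+a,\qquad\Phi_k(-b;\bar h)=-\Phi_k(b;h),\qquad\Phi_k(\iota b;\iota h)=\iota\Phi_k(b;h).$$

### 4.2 Uniform Control over Backgrounds

Set
$$\kappa=\Lambda^{-11},\qquad\rho=\Lambda^{7}\kappa^2=\Lambda^{-15},\qquad\kappa_k=\kappa(\ell_k/L)^s,\qquad\eta_k=\Lambda\kappa^2\kappa_k.$$
Condition 1 gives
$$\varepsilon\ell_k^s\le\Lambda^{-8}\eta_k.\tag{4}$$
The backgrounds range over the convex sets
$$\mathcal D_k(r)=\{b:\ \|\operatorname{Im}b\|_\infty\le r,\ [b]_k\le r\kappa_k\}.$$
With $r_k=2-k/\Lambda$, abbreviate $\mathcal D_k=\mathcal D_k(r_k)$ and $\mathcal D_k^\circ=\mathcal D_k(r_k-\frac1{2\Lambda})$. Since $s\le1$,
$$\mathcal D_n\subset\mathcal D_j(r_j-1/\Lambda)\subset\mathcal D_j^\circ\qquad(j<n\le K).\tag{5}$$

Let $\mathcal G_k$ be the event that
$$\|O_j(b,v)\|_{j,w}\le\eta_j$$
for all $j\le k$, all observables $O$, all $b\in\mathcal D_j$, and all $v$ with $|v|_j\le\kappa^2$. On this event, one more step changes the observables by much less than $\eta_k$.

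**Lemma 3.** *Let $k\le K$. On $\mathcal G_k$, the following hold for $b\in\mathcal D_k^\circ$ and $|v|_k\le\kappa^2$:*
$$|T_k(b)-b|_k\le\rho\kappa_k,\qquad|DT_k(b)v-v|_k\le\rho|v|_k,\tag{6}$$
$$|T_k(b)-b-Q_k(T_k(b))|_k\le\rho^J,\tag{7}$$
$$\|O_{k+1}(b,v)-O_k(b,v)\|_{k,w}\le\rho\eta_k.\tag{8}$$
*In particular, $T_k$ maps $\mathcal D_k^\circ$ into $\mathcal D_k$.*

The increments in (8) must later be tested on much larger scales, where a nonzero mean would accumulate. The symmetries prevent this.

**Lemma 4.** *Let $j<k\le K$, let $O$ have weight $w$, and put*
$$A(b,v)=\mathbb E\big[\{O_{j+1}(b,v)-O_j(b,v)\}\mathbf 1_{\mathcal G_k}\big].$$
*Then $A$ is entire in $b$. If $\Lambda\ell_{j+1}<L/2$ and $b$ agrees on $B(x,\Lambda\ell_{j+1})$ with a polynomial of degree less than $w$, then $A(b,v)(x)=0$.*

These lemmas give the probabilistic part of the argument.

**Proposition 5.** *Under Condition 1, $\mathbb P(\mathcal G_K)\ge1-e^{-\Lambda}$.*

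## 5. Calibration by a Loop of Configurations

Applied to constant backgrounds, the iteration produces a loop of configurations with the following properties.

**Condition 2.** There is a continuously differentiable map $\Theta:\mathbb R\to\mathbb R^{\mathbb T}$ with $\Theta(a+2\pi)=\Theta(a)+2\pi$ such that:

1. $\|\Theta(a)-a\|_\infty\le\delta$ and $\|\Theta'(a)-1\|_\infty\le\delta$ for all $a$.
2. The residual $R(a)=\operatorname{div}\sin\nabla\Theta(a)+\tau(\Theta(a))$ satisfies $\|R(a)\|_\infty\le\delta L^{-2}$ for all $a$.
3. The current $I_\mu=\frac1{2\pi}\int_0^{2\pi}M_\mu(\Theta(a),\Theta'(a))\,da$ satisfies $|\operatorname{avg}I_\mu|\le\delta/L$ and $\|G*\nabla_\nu I_\mu\|_\infty\le\delta$ for all $\mu,\nu$.

**Proposition 6.** *Under Condition 1 and on $\mathcal G_K$, the map $\Theta(a)=\Phi_{K+1}(a)$ satisfies Condition 2 with $\delta=\Lambda^{-4}$.*

For $\delta<1$, each $\Theta_x$ induces a diffeomorphism of the circle. Hence every spin configuration can be written as
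$$\theta_x=\Theta_x(\alpha_x),\qquad\alpha\in[0,2\pi)^{\mathbb T}.\tag{9}$$
Let $g_\mu(x)\in(-\pi,\pi]$ be the value of $\nabla_\mu\alpha(x)$ modulo $2\pi$. In these coordinates the random field disappears from the lower bound on the energy, apart from a small error.

**Proposition 7.** *There is an absolute constant $\delta_0>0$ with the following property. If Condition 2 holds with $\delta\le\delta_0$, then every configuration satisfies*
$$H(\theta)-H(\Theta(0))\ge\tfrac1{10}\|g\|_2^2-C\delta L^{d-2}.$$

This statement is deterministic, and it puts no restriction on the vortices or the winding numbers of $\theta$.

## 6. The Main Result

**Theorem 8.** *Let $d\in\{3,4\}$ and assume Condition 1. With probability at least $1-e^{-\Lambda}$, the ground state satisfies*
$$1-|m_L|^2\le C\Lambda^{-4}.$$
*Moreover, $\mathbb E|\sigma_x-\sigma_y|^2\le C\Lambda^{-4}$ for all $x,y\in\mathbb T$.*

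*Proof.* By Propositions 5 and 6, Condition 2 holds with $\delta=\Lambda^{-4}$ with the stated probability. Write the ground state in the form (9). Its energy is at most $H(\Theta(0))$, so Proposition 7 gives $\|g\|_2^2\le C\delta L^{d-2}$. By the Poincaré inequality,
$$\operatorname{avg}\big|e^{i\alpha}-\operatorname{avg}e^{i\alpha}\big|^2\le CL^{2-d}\|g\|_2^2\le C\delta.$$
Since $|\sigma_x-e^{i\alpha_x}|\le\delta$, we obtain $1-|m_L|^2=\operatorname{avg}|\sigma-m_L|^2\le C\delta$.

Translation invariance gives $\mathbb E|\sigma_x-m_L|^2\le C\delta+e^{-\Lambda}$ for every $x$. The second claim follows. ∎

## 7. Application: The Correlation Length

For the opposite direction, we combine a disorder-averaged form of the Bogoliubov inequality used by Mermin and Wagner (1966) with the inequality of Schwartz and Soffer (1985). The Appendix derives both in the form needed here.

**Proposition 9.** *For $0<\varepsilon\le1$ and $L\ge3$,*
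$$\mathbb E|m_L|\le C(\varepsilon^2L)^{-1/8}\quad(d=3),\qquad\mathbb E|m_L|\le C(\varepsilon^2\log L)^{-1/4}\quad(d=4).$$

**Corollary 10.** *For all sufficiently small $\varepsilon$,*
$$\frac{c\,\varepsilon^{-2}}{\log^{80}(1/\varepsilon)}\le\xi(\varepsilon)\le C\varepsilon^{-2}\qquad(d=3),$$
$$\exp(c\varepsilon^{-1/40})\le\xi(\varepsilon)\le\exp(C\varepsilon^{-2})\qquad(d=4).$$

*Proof.* The upper bounds follow from Proposition 9. For $d=3$, take $\Lambda=\lceil2\log(1/\varepsilon)\rceil$. Then Condition 1 holds for every $L\le\varepsilon^{-2}\Lambda^{-80}$. For $d=4$, take $\Lambda=\lfloor\varepsilon^{-1/40}\rfloor$. Then it holds for every $L\le e^\Lambda$. In both ranges, Theorem 8 gives $\mathbb E|m_L|>1/2$. ∎

## 8. Discussion

We have shown that the XY ground state stays ordered almost up to the Imry–Ma length in three dimensions, and up to a stretched exponential length in four.

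The exponent $1/40$ has not been optimized. Reaching the predicted exponent $2$ would require more than better bookkeeping, since Condition 2 asks for closeness to a constant at every site. Already in the linearized problem, the largest deviation is of order $\varepsilon\log L$.

Our results concern zero temperature, periodic boundary conditions and circle-valued spins. At positive temperature, thermal fluctuations would also have to be controlled. For $O(n)$ spins with $n\ge3$, one would need a replacement for the angle variable that respects the rotation symmetry. We do not address long-range order in infinite volume for $d\ge5$, where the events $\mathcal G_k$ fail in rare regions.

## Appendix

### A. Technical Proofs for Section 3

**Proof of Lemma 1.** For (i), write $\zeta=\sum_z\zeta\chi_z^k$. At most $Cq^d$ terms are nonzero, and each is $C|\zeta|_k$ times a $k$-test.

For (ii), we use the standard estimate
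$$|\nabla^\beta G(x)|\le C_\beta(1+|x|)^{2-d-|\beta|},$$
which is uniform in $L$. To obtain it, split the Fourier multiplier of $G$ smoothly into dyadic pieces. By summation by parts, the piece with frequencies of order $1/t$, where $1\le t\le L$, contributes at most $C_{\beta,p}\,t^{2-d-|\beta|}(1+|x|/t)^{-p}$ for every $p$. These bounds sum to the estimate.

For $k\ge1$, the kernel $\Gamma_k$ vanishes on $B(0,\ell_k/4)$. Therefore $\|\nabla^\beta\Gamma_k\|_\infty\le C_\beta\ell_k^{2-d-|\beta|}$ for all $0\le k\le K$.

For $|\beta|\le4$, we have $\nabla^\beta(\Gamma_k*\nabla^\gamma f)(x)=\langle\zeta,f\rangle$ with $\zeta=(\nabla^{\beta+\gamma}\Gamma_k)(x-\cdot)$. This function is supported in a ball of radius $2\Lambda\ell_k$ and satisfies $|\zeta|_k\le C\ell_k^{\,w-d-|\beta|}$. Now apply (i). ∎

### B. Technical Proofs for Section 4

We repeatedly use the following form of Cauchy's estimate. The $|\cdot|_k$-neighborhood of radius $t\kappa_k$ of $\mathcal D_k(r)$ lies in $\mathcal D_k(r+t)$. Consequently, if $F$ is an entire map into a normed space, then
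$$\sup_{b\in\mathcal D_k(r)}\|DF(b)f\|\le\frac{|f|_k}{t\kappa_k}\sup_{b\in\mathcal D_k(r+t)}\|F(b)\|.\tag{10}$$
We always take $t=1/(4\Lambda)$.

#### B.1 Proof of Lemma 2

Suppose that $\Phi_k$ has range of dependence at most $\Lambda\ell_k-1$. This is true for $k=0$. Then $O_k$ and $S\circ\Phi_k$ have range at most $\Lambda\ell_k=\ell_{k+1}$, so $Q_k$ has range at most $2\ell_{k+1}$. Hence $\Phi_{k+1}$ has range at most $(2J+1)\ell_{k+1}\le\Lambda\ell_{k+1}-1$. This proves (i).

For (ii), note that
$$S(\theta)(x)=\tau(\theta)(x)+\sum_{y\sim x}\{\sin(\theta_y-\theta_x)-(\theta_y-\theta_x)\}.$$
Therefore
$$S(\theta+a;e^{ia}h)=S(\theta;h),\qquad S(-\theta;\bar h)=-S(\theta;h),\qquad S(\iota\theta;\iota h)=\iota S(\theta;h).$$
Since $\Gamma_k$ is even, the three identities of the lemma pass from $\Phi_k$ to each iterate $b^{(i)}$, and then to $\Phi_{k+1}$. ∎

#### B.2 Proof of Lemma 3

By Lemma 1(ii), on $\mathcal D_k$ we have
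$$|Q_k(b)|_k\le C\Lambda^4\eta_k=C\Lambda^5\kappa^2\kappa_k.$$
Put $\mathcal D'=\mathcal D_k(r_k-\frac1{4\Lambda})$. By (10), the operator norm of $DQ_k$ with respect to $|\cdot|_k$ is at most $C\Lambda^6\kappa^2=C\rho/\Lambda$ on $\mathcal D'$.

Let $b\in\mathcal D_k^\circ$. By induction, all iterates $b^{(i)}$ are within $C\Lambda^5\kappa^2\kappa_k$ of $b$, and so lie in the convex set $\mathcal D'$. Successive differences contract by a factor of at most $\rho$, which gives (7). The recursion $Db^{(i+1)}=\mathrm{Id}+DQ_k(b^{(i)})Db^{(i)}$ gives $\|Db^{(i)}-\mathrm{Id}\|\le C\rho/\Lambda$ for all $i$. This proves (6).

Each $O_k(b,v)$ is either linear in $v$ or independent of $v$. Together with (10), this gives
$$\|O_k(\tilde b,\tilde v)-O_k(b,v)\|_{k,w}\le\eta_k\Big(\frac{4\Lambda|\tilde b-b|_k}{\kappa_k}+\frac{|\tilde v-v|_k}{\kappa^2}\Big)\tag{11}$$
for $b,\tilde b\in\mathcal D'$, $|v|_k\le\kappa^2$ and any $\tilde v$. Take $\tilde b=T_k(b)$ and $\tilde v=DT_k(b)v$. The right side is then at most $C\rho\eta_k/\Lambda$, and (3) gives (8). ∎

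#### B.3 Proof of Lemma 4

On $\mathcal G_0$ the field $h$ is bounded, as one sees by testing $\tau(b)$ with $b=0$ and $b=\pi/2$. Hence $A$ is well defined and entire.

The law of $h$ is invariant under $h\mapsto e^{ia}h$, $h\mapsto\bar h$ and $h\mapsto\iota h$. The event $\mathcal G_k$ is invariant as well. Indeed, by Lemma 2(ii), the first transformation, combined with $b\mapsto b+a$, leaves every observable unchanged. The second, combined with $b\mapsto-b$ at fixed $v$, changes the sign of every observable. The third, combined with $(b,v)\mapsto(\iota b,\iota v)$, reflects $\tau$, and reflects $N_\mu$ and $M_\mu$ up to a sign and a unit translation. All these operations preserve the sets of backgrounds, directions and tests.

It follows that $A(b+a,v)=A(b,v)$ for real $a$, and hence for complex $a$. It also follows that $A(-b,v)=-A(b,v)$. Thus $A$ vanishes for constant $b$, and Lemma 2(i) settles the case $w=1$.

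If $w=2$, then $O=\tau$ and $v$ plays no role. An affine $b$ satisfies $\iota b=2b(x)-b$ on the ball in question. Therefore
$$A(b)(x)=A(\iota b)(x)=A(2b(x)-b)(x)=-A(b)(x).\qquad∎$$

#### B.4 Proof of Proposition 5

We show by induction that $\mathbb P(\mathcal G_k^c)\le(k+1)e^{-\Lambda^5}$ for $k\le K$. This implies the proposition.

For any $n\le K$, $b\in\mathcal D_n$ and $|v|_n\le\kappa^2$, we have
$$\|N_\mu(b)\|_\infty+\|M_\mu(b,v)\|_\infty\le\frac{C\kappa^2\kappa_n}{\ell_n}=\frac{C\eta_n}{\Lambda\ell_n}.\tag{12}$$
If $\max_x|h_x|\le\Lambda^3$, then (4) also gives $\|\tau(b)\|_\infty\le C\Lambda^{-5}\eta_0$ on $\mathcal D_0$, so $\mathcal G_0$ holds. The exceptional probability is at most $L^de^{-\Lambda^6/2}\le e^{-\Lambda^5}$.

Now assume the bound for $k$, and let $n=k+1\le K$. Fix an observable $O$ of weight $w$, and put
$$\mathcal B=\eta_n\ell_n^{\,d-w}.$$
Call a triple $(b,v,\zeta)$ *admissible* if $b\in\mathcal D_n$, $|v|_n\le\kappa^2$, and $\zeta$ is an $n$-test. We must bound $|\langle\zeta,O_n(b,v)\rangle|$ by $\mathcal B$ for all admissible triples. On $\mathcal G_k$, Lemma 1(i) and (8) give
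$$|\langle\zeta,O_n(b,v)-O_k(b,v)\rangle|\le C\Lambda^2\rho\mathcal B\le\mathcal B/4.\tag{13}$$
It therefore suffices to bound $|\langle\zeta,O_k(b,v)\rangle|$ by $3\mathcal B/4$.

**Step 1: decomposition for a fixed triple.** Fix a deterministic admissible triple and write
$$\langle\zeta,O_k(b,v)\rangle=\langle\zeta,O_0(b,v)\rangle+\sum_{j<k}\sum_{z\in Z_j}Y_{j,z},\qquad Y_{j,z}=\langle\zeta\chi_z^j,\,O_{j+1}(b,v)-O_j(b,v)\rangle.$$

If $w=1$, the first term is at most $C\mathcal B/\Lambda$ in modulus by (12). If $w=2$, it is a centered complex Gaussian variable with variance at most $C\varepsilon^2\ell_n^d$. By (4), $\varepsilon\ell_n^{d/2}\le\Lambda^{-8}\mathcal B$. So this term is at most $C\Lambda^{-5}\mathcal B$ in modulus, outside an event of probability $4e^{-\Lambda^6}$.

Fix $j<k$ and put $q=\ell_n/\ell_j$. At most $Cq^d$ indices $z$ contribute. By (5) and (8), on $\mathcal G_k$ we have $|Y_{j,z}|\le B_j$, where
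$$B_j=C\rho\eta_j\ell_j^{\,d-w}=C\rho\mathcal B\,q^{\,w-d-s}.\tag{14}$$
Define $\widetilde Y_{j,z}=Y_{j,z}\mathbf 1\{|Y_{j,z}|\le B_j\}$. This variable equals $Y_{j,z}$ on $\mathcal G_k$.

**Step 2: fluctuations.** By Lemma 2(i), $\widetilde Y_{j,z}$ depends only on $h$ in $B(z,2\Lambda^2\ell_j)$. The indices $z$ can therefore be divided into at most $C\Lambda^8$ classes, with independent variables in each class.

Apply Hoeffding's inequality to the real and imaginary parts in each class. Outside an event of probability $C\Lambda^8e^{-\Lambda^6}$,
$$\Big|\sum_z(\widetilde Y_{j,z}-\mathbb E\widetilde Y_{j,z})\Big|\le C\Lambda^{11}q^{d/2}B_j\le C\Lambda^{11}\rho\mathcal B\,q^{w-2}\le C\Lambda^{11}\rho\mathcal B.\tag{15}$$
Here we used $d/2+s=2$.

**Step 3: means.** We claim that
$$|\mathbb E[Y_{j,z}\mathbf 1_{\mathcal G_k}]|\le C\Lambda^6q^{\,s-w}B_j.\tag{16}$$
This is immediate if $q^{w-s}\le\Lambda^6$. Otherwise $q>\Lambda^3$, so the ball $B(z,4\Lambda^2\ell_j)$ does not wrap around the torus.

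Let $P$ be the discrete Taylor polynomial of $b$ at $z$ of degree $w-1$. Let $\chi$ be a cutoff with $|\chi|_j\le C$ that equals one on $B(z,2\Lambda^2\ell_j)$ and is supported in $B(z,3\Lambda^2\ell_j)$. Since $[b]_n\le2\kappa_n$, the function $f=\chi(b-P)$ satisfies
$$|f|_j\le C\kappa_n(\Lambda^2/q)^w\le C\Lambda^4q^{\,s-w}\kappa_j\le C\Lambda^{-2}\kappa_j.$$
By (5), the segment from $b$ to $b-f$ lies in $\mathcal D_j(r_j-\frac3{4\Lambda})$.

With $A$ as in Lemma 4, put $F(b')=\langle\zeta\chi_z^j,A(b',v)\rangle$. By (8), $|F|\le B_j$ on $\mathcal D_j^\circ$. By Lemma 4, $F(b-f)=0$. Hence (10) gives $|F(b)|\le4\Lambda B_j|f|_j/\kappa_j$, which proves (16).

The expectations $\mathbb E\widetilde Y_{j,z}$ and $\mathbb E[Y_{j,z}\mathbf 1_{\mathcal G_k}]$ differ by at most $B_j\mathbb P(\mathcal G_k^c)$. The induction hypothesis gives $\mathbb P(\mathcal G_k^c)\le L^{-2}\le q^{s-w}$. Thus (14) and (16) yield
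$$\sum_z|\mathbb E\widetilde Y_{j,z}|\le C\Lambda^6\rho\mathcal B.\tag{17}$$
Sum (15) and (17) over the at most $\Lambda$ values of $j$, and recall that $\rho=\Lambda^{-15}$. For each fixed admissible triple we obtain
$$\mathbb P\big(\mathcal G_k\cap\{|\langle\zeta,O_k(b,v)\rangle|>\mathcal B/2\}\big)\le C\Lambda^9e^{-\Lambda^6}.\tag{18}$$

**Step 4: uniformity.** Fix $x$, and consider the admissible triples with $\zeta$ supported in $B(x,\ell_n)$. By periodicity, we may assume that $\operatorname{Re}b(x)\in[0,2\pi)$.

For each of the three functions $f=b/\kappa_n$, $v/\kappa^2$ and $\zeta$, record the numbers
$$\ell_k^{|\gamma|}\nabla^\gamma f(z),\qquad|\gamma|\le3,\quad z\in Z_k\cap B(x,4\ell_n),$$
to precision $\Lambda^{-4}$. There are at most $C\Lambda^4$ such numbers, each of modulus at most $C/\kappa_n\le e^{2\Lambda}$. Including the choice of $x$, there are at most $\exp(C\Lambda^5)$ records. Choose one admissible representative of each record that occurs.

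Each of the three functions satisfies $\ell_k^4\|\nabla^\gamma f\|_\infty\le2\Lambda^{-4}$ for $|\gamma|=4$. If $f$ and $\tilde f$ have the same record, summing differences along paths from $Z_k$ gives
$$\ell_k^{|\gamma|}|\nabla^\gamma(f-\tilde f)|\le C\Lambda^{-4}\quad\text{on }B(x,3\ell_n),\qquad|\gamma|\le4.$$

Let $(\tilde b,\tilde v,\tilde\zeta)$ be the representative of $(b,v,\zeta)$. Take a cutoff $\chi$ with $|\chi|_k\le C$ that equals one on $B(x,2\ell_n)$ and is supported in $B(x,\frac52\ell_n)$. By Lemma 2(i), the quantity $\langle\tilde\zeta,O_k(\tilde b,\tilde v)\rangle$ does not change when $\tilde b$ and $\tilde v$ are replaced by $b+\chi(\tilde b-b)$ and $v+\chi(\tilde v-v)$. After this replacement,
$$|\tilde b-b|_k\le C\Lambda^{s-4}\kappa_k,\qquad|\tilde v-v|_k\le C\Lambda^{-4}\kappa^2,\qquad|\tilde\zeta-\zeta|_k\le C\Lambda^{-4}.$$
In particular, $\tilde b\in\mathcal D_k^\circ$ by (5). On $\mathcal G_k$, Lemma 1(i) and (11) now give
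$$|\langle\zeta,O_k(b,v)\rangle-\langle\tilde\zeta,O_k(\tilde b,\tilde v)\rangle|\le C\Lambda^d\ell_k^{\,d-w}\Lambda^{s-3}\eta_k=C\Lambda^{w-3}\mathcal B\le\mathcal B/4.$$

Apply (18) to all representatives and all observables. Together with (13), this gives
$$\mathbb P(\mathcal G_k\setminus\mathcal G_{k+1})\le\exp(C\Lambda^5-\Lambda^6)\le e^{-\Lambda^5},$$
which completes the induction. ∎

### C. Technical Proofs for Section 5

#### C.1 Proof of Proposition 6

For real $a$, put $b_{K+1}=a$ and $b_k=T_k(b_{k+1})$. Real constants belong to $\mathcal D_K^\circ$, so Lemma 3 and (5) give $b_k\in\mathcal D_k$ for all $k\le K$. Also $\Theta=b_0=\Phi_k(b_k)$ for every $k$. The periodicity of $\Theta$ follows from Lemma 2(ii).

By (6), the derivatives in $a$ satisfy $|b_k'|_k\le(1+\rho)^{K+1}\le2$. Summing (6) over $k$ gives $\|\Theta-a\|_\infty\le\Lambda\rho$ and $\|\Theta'-1\|_\infty\le2\Lambda\rho$. This proves the first property.

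Since $Q_k(b_k)=\Gamma_k*S(\Theta)$, summing (7) gives
$$\Theta=a+G*S(\Theta)+e,\qquad\|e\|_\infty\le\Lambda\rho^J\le\Lambda^{-5}L^{-2}.$$
Applying $\Delta$, we find
$$R=\Delta\Theta+S(\Theta)=\operatorname{avg}\tau(\Theta)+\Delta e.$$
Lemma 1(i) with $\zeta=1$ gives, for any $f$,
$$|\operatorname{avg}f|\le C(\Lambda/L)^w\|f\|_{K,w}.\tag{19}$$
Because $\|\tau(\Theta)\|_{K,2}\le\eta_K\le\Lambda^{-32}$, the second property follows.

Finally, $\Theta'=D\Phi_k(b_k)b_k'$, and $M_\mu$ is linear in its second argument. Hence
$$\|I_\mu\|_{k,1}\le2\eta_k/\kappa^2\le2\Lambda^{-10}\qquad(k\le K).$$
By (19), $|\operatorname{avg}I_\mu|\le C\Lambda^{-9}/L$. By Lemma 1(ii),
$$\|G*\nabla_\nu I_\mu\|_\infty\le\sum_{k\le K}|\Gamma_k*\nabla_\nu I_\mu|_k\le C\Lambda^{-5}.$$
This proves the third property. ∎

#### C.2 Proof of Proposition 7

For an edge $e=(x,y)$ with $y=x+e_\mu$, write $j_e(a)=\sin\{\Theta_y(a)-\Theta_x(a)\}$. The function $j_e(\Theta_y'-\Theta_x')$ is the derivative of a periodic function. Therefore
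$$2\pi I_e=\int_0^{2\pi}j_e\Theta_x'\,da=\int_0^{2\pi}j_e\Theta_y'\,da.\tag{20}$$
The definition of $R$ gives
$$\frac{d}{da}U_x(\Theta_x(a))=\{\operatorname{div}j(a)-R(a)\}(x)\,\Theta_x'(a).\tag{21}$$
Integrating (21) over a period and using (20), we get $2\pi\operatorname{div}I(x)=\int_0^{2\pi}R(a)(x)\Theta_x'(a)\,da$. Consequently,
$$\|\operatorname{div}I\|_\infty\le\delta L^{-2}.\tag{22}$$

**Step 1: moving the field to the edges.** Put $V(t)=1-\cos t$, and define
$$W_e(a,a')=V\big(\Theta_y(a')-\Theta_x(a)\big)-V\big(\Theta_y(0)-\Theta_x(0)\big)+\int_0^aj_e\Theta_x'-\int_0^{a'}j_e\Theta_y'.$$
Integrate (21) from $0$ to $\alpha_x$ and sum over $x$. This gives
$$H(\theta)-H(\Theta(0))\ge\sum_eW_e(\alpha_x,\alpha_y)-2\pi\delta L^{d-2}.$$
By (20), $W_e(a,a'+2\pi)=W_e(a,a')-2\pi I_e$. Since $\nabla\alpha-g$ takes values in $2\pi\mathbb Z$,
$$\sum_eW_e(\alpha_x,\alpha_y)=\sum_eW_e(\alpha_x,\alpha_x+g_e)+\langle I,g\rangle-\langle I,\nabla\alpha\rangle.$$
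By (22), $|\langle I,\nabla\alpha\rangle|=|\langle\operatorname{div}I,\alpha\rangle|\le2\pi\delta L^{d-2}$. Therefore
$$H(\theta)-H(\Theta(0))\ge\sum_eW_e(\alpha_x,\alpha_x+g_e)+\langle I,g\rangle-4\pi\delta L^{d-2}.\tag{23}$$

**Step 2: the edge terms.** Differentiation shows that $W_e(a,a)=0$. Hence, for $|t|\le\pi$,
$$W_e(a,a+t)=\int_a^{a+t}\Big[\sin\{\Theta_y(u)-\Theta_x(a)\}-\sin\{\Theta_y(u)-\Theta_x(u)\}\Big]\Theta_y'(u)\,du.$$
The bracket equals $\sin(X+Y)-\sin Y$, where
$$X=\Theta_x(u)-\Theta_x(a)=(u-a)(1+O(\delta)),\qquad Y=\Theta_y(u)-\Theta_x(u)=O(\delta).$$
It is therefore $\sin(u-a)+O(\delta|u-a|)$, and
$$W_e(a,a+t)\ge1-\cos t-C\delta t^2\ge(2/\pi^2-C\delta)t^2.\tag{24}$$

**Step 3: the current term.** For an edge field $f$, write $f_{\mu\nu}=\nabla_\mu f_\nu-\nabla_\nu f_\mu$. Lagrange's identity, applied to each nonzero Fourier mode, gives the Hodge identity
$$\langle I,g\rangle=L^d\sum_\mu(\operatorname{avg}I_\mu)(\operatorname{avg}g_\mu)+\langle G*\operatorname{div}I,\operatorname{div}g\rangle+\sum_{\mu<\nu}\langle G*I_{\mu\nu},g_{\mu\nu}\rangle.$$

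By Condition 2, the first term is at most $C\delta L^{d/2-1}\|g\|_2$ in modulus. The second obeys the same bound, because (22) gives
$$\|\nabla G*\operatorname{div}I\|_2\le CL\|\operatorname{div}I\|_2\le C\delta L^{d/2-1}.$$
For the third term, the vorticity $g_{\mu\nu}$ takes values in $2\pi\mathbb Z$. Hence
$$\|g_{\mu\nu}\|_1\le\|g_{\mu\nu}\|_2^2\le C\|g\|_2^2,$$
while $\|G*I_{\mu\nu}\|_\infty\le2\delta$. Altogether,
$$|\langle I,g\rangle|\le C\delta\big(\|g\|_2^2+L^{d-2}\big).$$
Insert this bound and (24) into (23). Since $2/\pi^2>1/5$, the proposition follows for small $\delta_0$. ∎

### D. Technical Proofs for Section 7

**Proof of Proposition 9.** Add a uniform field $u>0$, so that the nonrandom part of the energy becomes
$$H_0(\theta)=\sum_{x,\mu}\{1-\cos\nabla_\mu\theta(x)\}-u\sum_x\cos\theta_x.$$
Let $\langle\cdot\rangle_\beta$ be the Gibbs expectation for $H_0+\sum_xU_x$ at inverse temperature $\beta$. Variances and covariances in Step 1 refer to this Gibbs measure. Put $\mathfrak m_\beta(u)=\mathbb E\langle\cos\theta_0\rangle_\beta$.

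**Step 1: the response to the uniform field.** Let $\varphi$ be a real eigenfunction of $-\Delta$ with eigenvalue $\lambda$ and $\|\varphi\|_2=1$. Write $\partial=\sum_x\varphi(x)\,\partial/\partial\theta_x$.

The substitution $\theta\mapsto\theta+t\varphi$ acts on the random part of the energy by rotating each $h_x$, which preserves the law of $h$. Differentiating at $t=0$ gives, for every smooth periodic $F$ that does not depend on $h$,
$$\mathbb E\langle\partial F\rangle_\beta=\beta\,\mathbb E\operatorname{Cov}(F,\partial H_0).$$
The choice $F=\partial H_0$ gives $\beta\,\mathbb E\operatorname{Var}(\partial H_0)\le\lambda+u$. For $F_\varphi=\sum_x\varphi(x)\sin\theta_x$, the left side equals $\mathfrak m_\beta(u)$. By the Cauchy–Schwarz inequality,
$$\beta\,\mathbb E\operatorname{Var}(F_\varphi)\ge\frac{\mathfrak m_\beta(u)^2}{\lambda+u}.$$

Gaussian integration by parts gives $\mathbb E[\langle\varphi,h_2\rangle\langle F_\varphi\rangle_\beta]=\varepsilon\beta\,\mathbb E\operatorname{Var}(F_\varphi)$. Therefore
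$$\mathbb E\langle F_\varphi\rangle_\beta^2\ge\frac{\varepsilon^2\mathfrak m_\beta(u)^4}{(\lambda+u)^2}.$$
Sum over an orthonormal eigenbasis. By Parseval's identity, the left sides sum to at most $L^d$. Letting $\beta\to\infty$, we find that the ground state value $\mathfrak m(u)$ satisfies
$$\mathfrak m(u)^4\le\frac1{\varepsilon^2\Sigma(u)},\qquad\Sigma(u)=L^{-d}\sum_\lambda(\lambda+u)^{-2}.\tag{25}$$

**Step 2: removing the uniform field.** Let $E(u)$ be the minimal energy in the uniform field $u\in\mathbb R$, and put $X_\pm=E(0)-E(\pm u)$. Using the ground state at field zero as a trial configuration gives
$$uL^d|\operatorname{Re}m_L|\le\max\{X_+,X_-\}.$$
Using the ground state at field $u$ as a trial configuration, together with symmetry, gives $\mathbb EX_\pm\le uL^d\mathfrak m(u)$.

Each $X_\pm$ is a $2\varepsilon L^{d/2}$-Lipschitz function of $h$. By the Gaussian Poincaré inequality, its standard deviation is at most $2\varepsilon L^{d/2}$. Since the law of $m_L$ is rotation invariant,
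$$\mathbb E|m_L|\le2\mathfrak m(u)+\frac{8\varepsilon}{uL^{d/2}}.\tag{26}$$

For $L^{-2}\le t\le1$, at least $cL^dt^{d/2}$ eigenvalues of $-\Delta$ are at most $t$. For $d=4$, take $u=1/L$, so that $\Sigma(u)\ge c\log L$. For $d=3$, we may assume $\varepsilon^2L\ge1$ and take $u=\varepsilon^2/L$, so that $\Sigma(u)\ge cu^{-1/2}$. In both cases, (25) and (26) give the stated bound. ∎
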